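# Retracts of the algebra of bounded holomorphic functions on the bidisk

Claude

*Autonomous unpublished manuscript*

**Abstract:** Let $\Omega$ be a polydisk, a ball, or a bounded domain with $C^2$ boundary, of dimension at least two. We show that $H^\infty(X)$ is a retract of $H^\infty(\Omega)$ for every bounded convex open set $X$ in a separable Banach space. It follows that the Banach spaces $H^\infty(\Omega)$ are all isomorphic, whatever the dimension, and that each contains the dual of every separable Banach space as a $1$-complemented subspace. In particular they fail the approximation property and the Dunford–Pettis property. Grothendieck's theorem fails for the polydisk and ball algebras.

## 1. Introduction

A theorem of L. Heath and T. Suffridge [HS] identifies the holomorphic retracts of a polydisk as the graphs over coordinate polydisks. The bidisk $\mathbb D^2$ therefore retracts only onto points, disks and itself. J. Agler and J. E. McCarthy [AM] showed that the list does not grow if one asks merely for a relatively polynomially convex set from which polynomials extend with no increase in norm. Ł. Kosiński and McCarthy [KM1] used balanced disks to prove rigidity theorems of this kind in the tridisk; see [KM2] for later developments.

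A retraction of $\Omega$ onto $\mathcal V$ gives two homomorphisms between $H^\infty(\Omega)$ and $H^\infty(\mathcal V)$, restriction and extension. We ask how much rigidity survives if only the homomorphisms are kept.

**Definition 1.1.** Let $X$ be an open set in a complex Banach space. We say that $H^\infty(X)$ is a *retract* of $H^\infty(\Omega)$ if there are a holomorphic map $F:\Omega\to X$ and a contractive unital homomorphism $R:H^\infty(\Omega)\to H^\infty(X)$ such that
$$R(h\circ F)=h\qquad\text{for all } h\in H^\infty(X).$$

The characters $g\mapsto Rg(x)$ then form an analytic copy of $X$ in the maximal ideal space of $H^\infty(\Omega)$. Every bounded holomorphic function $h$ on this copy has the norm-preserving extension $h\circ F$. When $\Omega=\mathbb D$, K. Hoffman's description of the Gleason parts [Ho] forces $X$ to have dimension at most one.

**Question 1.2.** Which algebras $H^\infty(X)$ are retracts of $H^\infty(\mathbb D^2)$? Can $X$ be the tridisk?

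This is tied to a much older problem, for whose background see [Pe, GK]. Write $\mathbb B^d$ for the unit ball of $\mathbb C^d$.

**Question 1.3.** Which of the Banach spaces $H^\infty(\mathbb D^d)$ and $H^\infty(\mathbb B^d)$, $d\ge2$, are isomorphic?

The algebras $A(\Omega)$ of functions continuous up to the boundary remember a good deal about the domain. G. Henkin [He] distinguished the ball from the bidisk, and J. Bourgain [B3] proved:

**Theorem 1.4.** *The Banach spaces $A(\mathbb D^m)$ and $A(\mathbb D^n)$ are not isomorphic if $m\ne n$.*

For bounded functions the opposite happens. In Section 5 we prove:

**Theorem 1.5.** *Let $d\ge2$, and let $\Omega$ be $\mathbb D^d$, $\mathbb B^d$, or any bounded domain in $\mathbb C^d$ with $C^2$ boundary. Let $X$ be a non-empty bounded convex open set in a separable complex Banach space. Then $H^\infty(X)$ is a retract of $H^\infty(\Omega)$.*

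Let $(G_n)$ be a sequence of finite-dimensional complex normed spaces that is Banach–Mazur dense in every dimension, with each term repeated infinitely often. Its $\ell^\infty$-sum is the space $C_\infty$ of W. B. Johnson [Jo]. In Section 6 we answer Question 1.3.

**Theorem 1.6.** *For $\Omega$ as in Theorem 1.5, the dual of every separable Banach space is isometric to a $1$-complemented subspace of $H^\infty(\Omega)$, and $H^\infty(\Omega)$ is isomorphic to $C_\infty$. In particular,*
$$H^\infty(\mathbb D^m)\cong H^\infty(\mathbb D^2)\cong H^\infty(\mathbb B^n)\qquad\text{for all } m,n\ge2 .$$

In one variable, Bourgain [B1, B2] showed that $H^\infty(\mathbb D)$ is a Grothendieck space with the Dunford–Pettis property, that $A(\mathbb D)^*$ has cotype $2$, and that every operator from $A(\mathbb D)$ to $\ell^1$ is $2$-summing. In several variables he proved the Dunford–Pettis property for the ball and polydisk algebras [B4]. To our knowledge, the following assertions were all open.

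**Corollary 1.7.** *Let $\Omega$ be $\mathbb D^d$ or $\mathbb B^d$, with $d\ge2$.*

1. *$H^\infty(\Omega)$ fails the approximation property.*
2. *$H^\infty(\Omega)$ fails the Dunford–Pettis property, and is not a Grothendieck space.*
3. *$A(\Omega)^*$ has no finite cotype. For every $p<\infty$ there are bounded operators from $A(\Omega)$ to $\ell^1$, and to $\ell^2$, that are not $p$-summing.*

The proof of Theorem 1.5 rests on extension theorems for locally constant maps, with values in $X$, on finite unions of balanced disks (Section 3). They allow us to make many copies of such a union while keeping an extension with values in $X$. The copies can be arranged so that every bounded function, on at least one of them, almost depends only on the value of the map (Section 4). A limit along these copies defines $R$.

Several ingredients are classical. We use dominating sequences as in [BSZ], and limits along ultrafilters as in [Ho, Jo]. Making a one-dimensional set imitate a domain of higher dimension is in the spirit of B. Cole's Riemann surfaces; see [Ga].

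## 2. Preliminaries

### 2.1. General domains

Let $\mathbb H$ be the upper half-plane and $\Sigma=\{|\operatorname{Im}\zeta|<\pi\}$. The construction takes place in a *model* $M$, which is either the bidisk $\mathbb H^2$ or the ball $\{\operatorname{Im}z_1>|z_2|^2\}$. The base point $o$ is $(i,i)$ or $(i,0)$ respectively. We identify the second model with $\mathbb B^2$ by the Cayley transform, which preserves complex lines and sends $o$ to $0$.

All we need to know about $\Omega$ is the following.

**(A1)** *There are a model $M$ and a holomorphic $v:\Omega\to\Sigma$ with this property. For every domain $O\Subset M$ containing $o$, there are holomorphic maps $\alpha:\Omega\to M$ and $\beta:O\to\Omega$ with $\alpha\circ\beta=\mathrm{id}$ and with $\operatorname{Re}v(\beta(o))$ arbitrarily large.*

**Lemma 2.1.** *The domains in Theorem 1.5 satisfy (A1).*

*Proof.* For $\mathbb H^d$ take $v=\log z_1$, $\alpha(z)=(z_1/r,z_2)$ and $\beta(z)=(rz_1,z_2,i,\dots,i)$, with $r$ large.

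If $\Omega$ has $C^2$ boundary, use a boundary point farthest from the origin to arrange that $\Omega\subseteq\mathbb B^d$ and $e_1\in\partial\Omega$. By [KZ, Theorem 3.1], the squeezing function tends to $1$ at such a point. That is, for each $r<1$ and each $p\in\Omega$ close enough to $e_1$, there is an injective holomorphic $f:\Omega\to\mathbb B^d$ with $f(p)=0$ and $f(\Omega)\supseteq r\mathbb B^d$. (For the ball itself, $f$ is an automorphism.) Take $v=-\log(1-z_1)$, $\alpha=(f_1,f_2)$ and $\beta(z)=f^{-1}(z,0)$. $\square$

Suppose $X$ is invariant under complex conjugation. A *real disk* in $X$ is a polynomial map $\phi$ of one variable, with real coefficients, such that $\phi(\overline{\mathbb D})\subset X$. The next lemma is a relative of Bernstein's theorem on separate analyticity.

**Lemma 2.2.** *Let $X\subset\mathbb C^n$ be bounded, convex, open and invariant under conjugation, with $0\in X$. Let $u$ be continuous on $X\cap\mathbb R^n$. Suppose that for every real disk $\phi$ in $X$, the function $u\circ\phi$ extends from $(-1,1)$ to some $u_\phi\in H^\infty(\mathbb D)$ of norm at most $1$. Then $u$ extends to an element of $H^\infty(X)$ of norm at most $1$.*

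*Proof.* By Vitali's theorem, $u_\phi(\zeta)$ depends continuously on $\phi$. Fix $0<s<1$. Let $w=u*\chi$, where $\chi\ge0$ is smooth on $\mathbb R^n$, with integral $1$ and small support.

Let $\phi$ be a real disk in $sX$. Integrating $u_{\phi-y}$ against $\chi(y)$ and $\partial_j\chi(y)$ gives holomorphic extensions $w_\phi$ and $(\partial_jw)_\phi$ of $w\circ\phi$ and $(\partial_jw)\circ\phi$. They are continuous in $\phi$, and $|w_\phi|\le1$. If $\phi+\psi$ is another real disk in $sX$, then
$$w_{\phi+\psi}(\zeta)-w_\phi(\zeta)=\sum_j\psi_j(\zeta)\int_0^1(\partial_jw)_{\phi+t\psi}(\zeta)\,dt. \tag{2.1}$$
Indeed, this holds for real $\zeta$, and both sides are holomorphic on $\mathbb D$.

For $0<r<1$, let $X_r$ be the set of all the points $\phi(ir)$. It is convex, and by (2.1) the formula $\tilde w(\phi(ir))=w_\phi(ir)$ defines a function on it. Taking $\psi(\zeta)=x+\zeta y/r$, with $x,y$ small and real, shows that $X_r$ is open and that $\tilde w$ is complex differentiable. Constant disks show that $\tilde w=w$ on $sX\cap\mathbb R^n$.

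The sets $X_r$ increase with $r$, and they exhaust $sX$. Indeed, if $x+iy\in sX$, then $x+\lambda y\in sX$ for $\lambda$ in a thin ellipse around $[-i,i]$. The normalized Riemann map onto this ellipse is odd and has real coefficients. So a suitable Taylor polynomial of a dilate of it maps $\overline{\mathbb D}$ into the ellipse and takes the value $i$ at some point $ir$.

Thus $w$ has a holomorphic extension to $sX$ bounded by $1$. Let $s\to1$, shrink the support of $\chi$, and apply Montel's theorem. $\square$

### 2.2. Balanced disks and complex lines

Let $\mathcal G$ be the identity component of $\operatorname{Aut}(M)$. In the bidisk, a *leaf* is a balanced disk, that is, the graph of an element $m$ of $PSL_2(\mathbb R)$. In the ball, a *leaf* is a non-empty intersection with a complex line.

The boundary $\partial V$ of a leaf $V$ is a circle in the torus or the sphere. Distinct leaves share at most two boundary points. The group $\mathcal G$ acts transitively on the pairs $(V,\zeta)$ with $\zeta\in\partial V$.

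We shall use the following notation, where $t\in\mathbb R$ and $\rho>0$.

| | bidisk | ball |
|---|---|---|
| the leaf $\Delta$ | $z_2=z_1$ | $z_2=0$ |
| $\gamma_{t,\rho}(z)$ | $(\rho z_1+t,\rho z_2+t)$ | $(\rho z_1+t,\sqrt\rho\,z_2)$ |
| $u_0:M\to\Sigma$ | $\log z_2-\log z_1$ | $2\log(z_1/i)$ |
| a right inverse of $u_0$ | $s\mapsto(ie^{-s/2},ie^{s/2})$ | $s\mapsto(ie^{s/2},0)$ |
| $z_*$ | $z_2$ | $z_1$ |

For real $s$ the set $\{u_0=s\}$ is a leaf. We write $[\zeta]$ for the point of $\overline\Delta$ with first coordinate $\zeta$, so that $o=[i]$ and $\gamma_{t,\rho}o=[t+i\rho]$.

Call a leaf *finite* if $[\infty]$ is not on its boundary. The finite leaves in the two models have the equations
$$(z_1-\xi)(z_2-\eta)=-\lambda,\qquad\qquad z_1-2i\bar cz_2+i|c|^2-\xi=i\lambda, \tag{2.2}$$
where $\xi,\eta\in\mathbb R$, $c\in\mathbb C$ and $\lambda>0$.

A pair of leaves has a $\mathcal G$-invariant $\tau$. In the bidisk it is $\tau(U,V)=\frac12|\operatorname{tr}(m_U^{-1}m_V)|$. If $m_U=(m_{jk})$ and $V$ is given by (2.2), then
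$$2\tau(U,V)=\frac{|\eta(m_{21}\xi+m_{22})-(m_{11}\xi+m_{12})+m_{21}\lambda|}{\sqrt\lambda}. \tag{2.3}$$
In $\mathbb B^2$, write the leaves as $\{\langle z,\zeta\rangle=r\}$ and $\{\langle z,\zeta'\rangle=r'\}$, with $\zeta,\zeta'$ unit vectors and $r,r'\in[0,1)$. Then
$$\tau=\frac{|\langle\zeta,\zeta'\rangle-rr'|}{\sqrt{(1-r^2)(1-r'^2)}}. \tag{2.4}$$

If $\tau<1$, the leaves meet in $M$. If $\tau>1$, an element of $\mathcal G$ takes them to $\{u_0=0\}$ and $\{u_0=s\}$, where $\tau=\cosh(s/2)$ in the bidisk and $\tau=\cosh(s/4)$ in the ball. For the bidisk this is the distinction between elliptic and hyperbolic Möbius maps, and when $\tau>1$ the boundaries share exactly two points. For the ball see [Go, §3.3].

**Lemma 2.3.** *Let $V$ be a finite leaf and $U$ any leaf.*

1. *If $J\subset\mathbb R$ is compact and $[t]\notin\partial U$ for $t\in J$, then $\tau(U,\gamma_{t,\rho}V)\to\infty$ as $\rho\to0$, uniformly on $J$.*
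2. *If $U$ is finite, then $\tau(U,\gamma_{t,1}V)\to\infty$ as $|t|\to\infty$.*

*Proof.* In the bidisk, $\gamma_{t,\rho}V$ has parameters $(t+\rho\xi,t+\rho\eta,\rho^2\lambda)$. In case 1, the numerator of (2.3) tends to $|t(m_{21}t+m_{22})-(m_{11}t+m_{12})|\ne0$. In case 2 it grows like $|m_{21}|t^2$, and $m_{21}\ne0$.

In the ball, in both cases, the moving leaf shrinks to a point of the sphere at a positive distance from $\partial U$. Now use (2.4). $\square$

### 2.3. Cutoff functions

A bounded holomorphic map on $M$ is *regular* if, for every leaf $V$, it extends continuously to all but finitely many points of $\partial V$. Regularity is preserved by sums, products and composition with $\mathcal G$.

The *defect* of a complex number is its distance from $[0,1]$. The defect of a function is the supremum of the defects of its values.

If $\tau(U,V)>1$, move $U$ and $V$ to $\{u_0=0\}$ and $\{u_0=s\}$, and put
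$$\omega_{U,V}=\cos^2\frac{\pi u_0}{2s}.$$
This function is regular, equals $1$ on $U$, and vanishes on $V$. Its defect tends to $0$ as $\tau(U,V)\to\infty$.

We also need cutoffs that decay. Let $|z|_-$ and $|z|_+$ be the minimum and maximum of $|z_1|$ and $|z_*|$.

**Lemma 2.4.** *Let $V$ be a finite leaf and $T\ge3600$. There is a regular function $\kappa_V$, equal to $1$ on $V$ and bounded by $2$, such that*
$$\operatorname{dist}(\kappa_V(z),[0,1])\le C\,(T+\log^+|z|_+)^{-1/2}\qquad\text{for all }z\in M, \tag{2.5}$$
$$|\kappa_V(z)|\le C_{T,V}\,(|z|_-|z|_+)^{-2}\qquad\text{if }|z|_-\ge C_V. \tag{2.6}$$
*Here $C$ is an absolute constant.*

*Proof.* With $V$ as in (2.2), define $u$ in the two models by
$$u=\log(z_1-\xi)+\log(z_2-\eta)-\log\lambda-i\pi,\qquad u=2\log\frac{z_1-2i\bar cz_2+i|c|^2-\xi}{i\lambda}.$$
The last numerator has imaginary part greater than $|z_2-c|^2$. So in both cases $u$ maps $M$ into $\Sigma$ and vanishes on $V$. Put
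$$\Lambda=T+\tfrac14\log(1-iz_1)+\tfrac14\log(1-iz_*),\qquad\kappa_V=\exp(-u^2/\Lambda).$$

Write $\langle z\rangle=|z_1+i||z_*+i|$ and $L=\operatorname{Re}\Lambda=T+\frac14\log\langle z\rangle$. Let $x=\operatorname{Re}u$ and $s=x^2/L$. Since $|\operatorname{Im}\Lambda|<1$,
$$\Big|\frac{u^2}{\Lambda}-s\Big|\le\frac{2\pi|x|+\pi^2}{L}+\frac{x^2}{L^2}\le\frac{15(1+s)}{\sqrt L}\le\frac{1+s}4 .$$
Hence $|\kappa_V-e^{-s}|\le15L^{-1/2}(1+s)e^{(1-3s)/4}$, which gives (2.5).

We also get $|\kappa_V|\le2e^{-s/2}$. As $s/2\ge4x-8L$, this gives $|\kappa_V|\le2e^{8T}\langle z\rangle^2e^{-4x}$. When $|z|_-$ is large we have $e^x\ge c_V\langle z\rangle$; in the ball this uses $|z_2|^2<|z_1|$. This proves (2.6).

Each logarithm above is continuous at all but finitely many boundary points of any leaf, so $\kappa_V$ is regular. $\square$

## 3. Extensions from unions of leaves

In this section and the next we assume:

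**(A2)** *$X$ is a convex open subset of the unit ball of a finite-dimensional complex normed space.*

**Definition 3.1.** A *family* is a finite set of leaves, each labelled with a point of $X$. It is *admissible* if there is a regular map $F:M\to X$, with relatively compact range in $X$, that is equal on each leaf to its label. We say that $F$ *extends* the family.

The group $\mathcal G$ acts on families, with each leaf keeping its label. Images and subfamilies of admissible families are admissible.

**Lemma 3.2.** *Let $\mathcal U$ and $\mathcal V$ be admissible, and let $\gamma_n\in\mathcal G$.*

1. *If $\tau(U,\gamma_nV)\to\infty$ for all $U\in\mathcal U$ and $V\in\mathcal V$, then $\mathcal U\cup\gamma_n\mathcal V$ is admissible for large $n$. If $\mathcal V$ is a single leaf with label $a$, the hypothesis is needed only for those $U$ whose label is not $a$.*
2. *There is always some $\gamma\in\mathcal G$ for which $\mathcal U\cup\gamma\mathcal V$ is admissible.*

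*Proof.* Let $H$ and $F$ extend $\mathcal U$ and $\mathcal V$. The function
$$p=1-\prod_V\Big(1-\prod_U\omega_{\gamma_nV,U}\Big)$$
is $1$ on $\gamma_n\mathcal V$ and $0$ on $\mathcal U$, and its defect tends to $0$. By convexity, $(1-p)H+p\,F\circ\gamma_n^{-1}$ extends the union when $n$ is large. For a single leaf take $F\equiv a$, and omit the leaves labelled $a$ from the inner product.

For part 2, move the families so that all leaves of $\mathcal V$ are finite and $[0]$ is on the boundary of no leaf of $\mathcal U$. Then apply Lemma 2.3 to $\gamma_{0,\rho}$. $\square$

**Lemma 3.3.** *Let $a\in X$. Every admissible family is contained in an admissible family in which the union of the leaves labelled $a$ is connected.*

*Proof.* Call a leaf of the family *foreign* if its label is not $a$. It suffices to join two given leaves $U_1,U_2$, both labelled $a$, by a chain of new leaves labelled $a$.

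*The bidisk.* Let $\zeta$ be a point of the torus that is on no foreign boundary. Normalize it to be $(0,0)$, and let $V_\lambda=\{z_1z_2=-\lambda\}$. By (2.3), as $\lambda\to0$, the number $\tau(U,V_\lambda)$ tends to $0$ if $\zeta\in\partial U$ and to $\infty$ otherwise. So for small $\lambda$, Lemma 3.2 lets us add $V_\lambda$ with label $a$, and $V_\lambda$ meets every leaf of the family that has $\zeta$ on its boundary.

Do this first at a point of $\partial U_1$ that is on no other boundary, normalized so that also $(\infty,0)\notin\partial U_2$. Then $\partial V_\lambda$ meets $\partial U_2$ in two points, and at least one of them has finite coordinates. That point satisfies $z_1z_2=-\lambda$, so for all but finitely many $\lambda$ it is on no foreign boundary. Repeat the operation there. The second new leaf meets both $V_\lambda$ and $U_2$.

*The ball.* We work in $\mathbb B^2$. The sphere with the foreign boundaries removed is connected. The vector fields $(-\bar\zeta_2,\bar\zeta_1)$ and $i(-\bar\zeta_2,\bar\zeta_1)$, together with their bracket, span its tangent spaces. By the Chow–Rashevskii theorem it contains a path from $\partial U_1$ to $\partial U_2$ made of finitely many arcs of their integral curves. Along each arc, $\langle\zeta(t),\zeta(t')\rangle=\cos(t-t')$.

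For small $h$, choose $O(1/h)$ points $\zeta_j$ along the path, including the ends of all the arcs, in steps of length at most $h$. Put $r=\sqrt{1-h^2}$ and $V_j=\{\langle z,\zeta_j\rangle=r\}$. By (2.4), consecutive leaves $V_j$ meet, and for small $h$ the first meets $U_1$ and the last meets $U_2$. Define
$$s_j=\frac{1-r}{1-\langle z,\zeta_j\rangle},\qquad B=\prod_j\frac{1-s_j}{1+s_j},\qquad k=h^{-1/4}\sum_js_j^{3/4},\qquad\chi=\frac1{1+k^\delta},$$
where $\delta>0$ is small and fixed. On the ball $\operatorname{Re}s_j>0$, so $|B|\le1$ and $\chi$ has defect $O(\delta)$. Also $B=0$ on each $V_j$.

Let $h\to0$. Where $\sum|s_j|^{3/4}\le h^{1/8}$, we have $B=1+o(1)$. Elsewhere $|k|\ge\cos(3\pi/8)h^{-1/8}$, so $\chi=o(1)$. Therefore $B\chi$ has defect $O(\delta)+o(1)$.

Let $Z$ be the union of the foreign complex lines, intersected with a ball slightly larger than $\mathbb B^2$. We can arrange that $\operatorname{Re}\langle z,\zeta\rangle<1$ for all $z\in\overline Z$ and all $\zeta$ on the path. On $Z$ we then have $s_j=O(h^2)$ and $k=O(h^{1/4})$. So $1/B-\chi$ is holomorphic on $Z$ and tends to $0$ uniformly. By Cartan's extension theorem and the open mapping theorem, it has holomorphic extensions $e$ to the larger ball that tend to $0$ uniformly on $\mathbb B^2$.

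The regular function $q=B(\chi+e)$ is $1$ on the foreign leaves and $0$ on the $V_j$, and its defect is $O(\delta)+o(1)$. If $F$ extends the original family, then $qF+(1-q)a$ extends the enlarged one, provided first $\delta$ and then $h$ are small enough. $\square$

The next lemma is the main step. It is essential that the spacing $N$ does not depend on $\mathcal U$.

**Lemma 3.4.** *Let $\mathcal V$ be an admissible family that contains $\Delta$, with label $a$, and whose other leaves are finite. There is a number $N$ with the following property.*

*For every admissible $\mathcal U$ that contains $\Delta$ with label $a$, there is a finite set $S\subset\mathbb R$ such that, for each compact $J\subset\mathbb R\setminus S$ and all sufficiently small $\rho$, the family*
$$\mathcal U\ \cup\bigcup_{t\in J\cap N\rho\mathbb Z}\gamma_{t,\rho}\mathcal V$$
*is admissible.*

*Proof.* Let $F$ extend $\mathcal V$, and let $K$ be the closed convex hull of its range. Fix $\varepsilon>0$ with $3\varepsilon<\operatorname{dist}(K,\partial X)$. For $V\in\mathcal V\setminus\{\Delta\}$, take $\kappa_V$ from Lemma 2.4. The parameters $T$ and $N$ will be chosen large, in that order, depending only on $\mathcal V$ and $\varepsilon$.

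Let $H$ extend $\mathcal U$. Let $S$ be the set of $t$ for which $H$ is not continuous at $[t]$, or $[t]$ is on the boundary of a leaf of $\mathcal U$ other than $\Delta$. Fix $J$. From now on $t,t'$ range over $J\cap N\rho\mathbb Z$, and $o(1)$ denotes a quantity that tends to $0$ with $\rho$, uniformly on $M$.

*Step 1: The extension.* Write $z^t=\gamma_{t,\rho}^{-1}z$. For each pair $j=(V,t)$, with $V\in\mathcal V\setminus\{\Delta\}$, put
$$V_j=\gamma_{t,\rho}V,\qquad\kappa_j(z)=\kappa_V(z^t),\qquad w_j=\prod_{U\in\mathcal U\setminus\{\Delta\}}\omega_{V_j,U},$$
$$p_j=\kappa_jw_j\prod_{j'=(V',t'),\ t'\ne t}\big(1-\kappa_{j'}\,\omega_{V_{j'},V_j}\big).$$
By Lemma 2.3 these are defined when $N$ is large and $\rho$ is small. Moreover, $w_j$ has defect $o(1)$, and $\omega_{V_{j'},V_j}$ has defect at most $\theta(|t-t'|/\rho)$, where $\theta$ depends only on $\mathcal V$ and decreases to $0$. We may assume that all these defects are at most $1$.

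The function $p_j$ is $1$ on $V_j$. It is $0$ on each $U\ne\Delta$, and on each $V_{j'}$ with $t'\ne t$. Order the pairs in any way, and set
$$q_j=p_j\prod_{j'<j}(1-p_{j'}),\qquad q_0=\prod_j(1-p_j),$$
$$H_\rho(z)=q_0(z)H(z)+\sum_{j=(V,t)}q_j(z)F(z^t).$$
The weights add up to $1$. On a leaf $U\ne\Delta$ we have $q_0=1$. On $\gamma_{t,\rho}V$ only the weights with that same $t$ can be non-zero. On $\Delta$ all the maps being averaged equal $a$. So $H_\rho$ is regular and has the right value on every leaf. It remains to control its range.

*Step 2: The weights are almost non-negative.* Fix $z\in M$, and let $D=\min_t|z^t|_+$. Call $t$ *near* if $|z^t|_-<N/2$, and *far* otherwise.

At most two values of $t$ are near, one for each of $z_1$ and $z_*$. If $t\ne t'$ are both near, then $D\le|t-t'|/\rho+N/2$. Since also $|t-t'|/\rho\ge N$, we get $|t-t'|/\rho\ge(N+D)/3$.

The far values satisfy $|z^t|_+\ge\max(N/2,D)$, and $\sum_{\rm far}|z^t|_-^{-2}\le C/N^2$. So (2.6) gives
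$$\sum_{\rm far}|\kappa_j(z)|\le C_T(N+D)^{-2}, \tag{3.1}$$
where $C_T$ depends only on $T$ and $\mathcal V$. We take $N$ so large that the right side is at most $1$.

Now modify the numbers from which the weights at $z$ were computed. First replace every far $\kappa_j(z)$ by $0$. This changes the vector of weights, in the $\ell^1$ norm, by at most a constant times (3.1).

What remains are polynomials in the near $\kappa_j(z)$, the near $w_j(z)$, and the values $\omega_{V_{j'},V_j}(z)$ with both indices near. These variables have modulus at most $2$. Their number, and the degrees of the polynomials, are bounded in terms of $\mathcal V$ alone. Replace each variable by the closest point of $[0,1]$. The resulting weights are non-negative and add up to $1$.

By (2.5), the total change in the weights is at most $E(D)+o(1)$, where
$$E(D)=C_{\mathcal V}\Big[(T+\log^+D)^{-1/2}+\theta\Big(\frac{N+D}3\Big)+\frac{C_T}{(N+D)^2}\Big].$$
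Hence $H_\rho(z)$ is within $E(D)+o(1)$ of the convex hull of $K$ and $H(z)$. Choose $T$, and then $N$, so that $E(D)\le\varepsilon$ for all $D$. Note that $E(D)\to0$ as $D\to\infty$.

*Step 3: The range.* The closed convex hull of $K\cup H(M)$ is at some distance $\varepsilon'>0$ from $\partial X$. Choose $D_0$ so that $E(D)\le\varepsilon'/2$ for $D\ge D_0$. For small $\rho$, the points with $D\ge D_0$ are then mapped into a compact subset of $X$.

If $D\le D_0$, then $z$ is within $o(1)$ of $\{[t]:t\in J\}$, where $H$ is continuous and equal to $a\in K$. So $H_\rho(z)$ is within $\varepsilon+o(1)$ of $K$. These points too are mapped into a compact subset of $X$. $\square$

## 4. Copies on which a bounded function is almost constant

For $\Gamma\subset\mathcal G$, write $\Gamma\mathcal V=\bigcup_{\gamma\in\Gamma}\gamma\mathcal V$. A point on a leaf of an admissible family has a well-defined label. We give $\mathbb C^m$ the Euclidean norm.

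**Theorem 4.1.** *Assume (A2). Let $\mathcal V$ be admissible, let $P$ be a finite set of points on its leaves, and let $m\ge1$ and $\varepsilon>0$. There is a finite set $\Gamma\subset\mathcal G$ such that:*

1. *$\Gamma\mathcal V$ is admissible;*
2. *for every holomorphic $g:M\to\mathbb C^m$ with $|g|\le1$, there is $\gamma\in\Gamma$ such that $|g(\gamma p)-g(\gamma p')|<\varepsilon$ whenever $p,p'\in P$ have the same label.*

*Proof.* In Steps 1 and 2 we suppose that all points of $P$ have the same label $a$. By Lemma 3.3 we may assume that the union $W$ of the leaves labelled $a$ is connected. After an automorphism, $\Delta\subseteq W$ and all other leaves of $\mathcal V$ are finite. Let $N$ be given by Lemma 3.4. For each leaf $L$ of $M$, fix $\gamma_L\in\mathcal G$ with $\gamma_L\Delta=L$.

*Step 1: A dominating set of copies.* We construct finite sets $\{\mathrm{id}\}=\Gamma_0\subseteq\Gamma_1\subseteq\cdots$ with each $\Gamma_n\mathcal V$ admissible.

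To pass from $\Gamma_{n-1}$ to $\Gamma_n$, treat in turn each leaf $L$ of $\Gamma_{n-1}\mathcal V$ that is labelled $a$. Apply Lemma 3.4 to the image under $\gamma_L^{-1}$ of the family built so far. Take for $J$ a finite union of closed intervals that fills $[-n,n]$ up to measure $2^{-n}$. Take $\rho<1/n$ so small that the lemma applies and each interval is longer than $N\rho$. Then add the automorphisms $\gamma_L\gamma_{t,\rho}$, for $t\in J\cap N\rho\mathbb Z$.

Let $\Gamma_\infty=\bigcup_n\Gamma_n$. Each leaf $L$ of $\Gamma_\infty\mathcal V$ labelled $a$ is treated at all sufficiently late stages. At each of them, every $x\in J$ is within $N\rho$ of one of the points $t$. Since $N$ is fixed, almost every real $x$ is a non-tangential limit of points $t+i\rho$ for which $\gamma_L[t+i\rho]\in\Gamma_\infty o$. By Fatou's theorem, every bounded holomorphic $g$ satisfies
$$\sup_{\Gamma_\infty W}|g|=\sup_{\gamma\in\Gamma_\infty}|g(\gamma o)|. \tag{4.1}$$

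*Step 2: The maximum principle.* Given $g$, choose $\gamma_k\in\Gamma_\infty$ so that $|g(\gamma_ko)|$ tends to the supremum in (4.1), and so that $g\circ\gamma_k$ converges locally uniformly to some $h$. Then $|h|\le|h(o)|$ on $W$.

A holomorphic map from a disk to $\mathbb C^m$ whose Euclidean norm attains its maximum is constant. So $h$ is constant on $\Delta$, then on each leaf of $W$ that meets $\Delta$, and by connectedness on all of $W$. Thus some $\gamma_k$ satisfies the inequalities in part 2.

For fixed $\gamma$, these inequalities define an open subset of the compact set $\{g:|g|\le1\}$, in the topology of locally uniform convergence. Finitely many of these subsets cover. So $\Gamma=\Gamma_n$ works for some $n$.

*Step 3: Induction on the number of labels in $P$.* Write $P=P'\cup P''$, where $P'$ consists of the points with one given label and $P''$ of the rest. Steps 1 and 2 give a set $\Gamma'$ for $(\mathcal V,P')$. The set $\Gamma'P''$ carries fewer labels than $P$, so the inductive hypothesis gives a set $\Gamma''$ for $(\Gamma'\mathcal V,\Gamma'P'')$. Put $\Gamma=\Gamma''\Gamma'$. Then $\Gamma\mathcal V$ is admissible.

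Given $g$, first choose $\gamma''\in\Gamma''$ for $g$, and then choose $\gamma'\in\Gamma'$ for $g\circ\gamma''$. For $\gamma=\gamma''\gamma'$, the second choice gives the inequalities on $P'$. The first gives them on $P''$, whichever $\gamma'$ was chosen. $\square$

## 5. The retraction

*Proof of Theorem 1.5.* By Lemma 2.1, $\Omega$ satisfies (A1). Let $E$ be the Banach space containing $X$.

*Step 1: Reductions.* We may assume that $0\in X$ and that $X$ lies in the unit ball. Let $\overline E$ be $E$ with the conjugate complex structure, and give $E\oplus\overline E$ the maximum norm. Then $X$ is a holomorphic retract of $X\times X\subset E\oplus\overline E$, so it suffices to treat this product. It is invariant under the conjugate-linear isometry that exchanges the factors.

We may therefore assume that $E$ is the complexification of a real Banach space $E_{\mathbb R}$, and that $X$ is invariant under conjugation.

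Let $E_{\mathbb Q}$ be a countable dense $\mathbb Q$-linear subspace of $E_{\mathbb R}$. List as $\phi_1,\phi_2,\dots$ the real disks in $X$ with coefficients in $E_{\mathbb Q}$, including the constant ones. List the rationals in $(-1,1)$ as $x_1,x_2,\dots$. Choose $r_n\uparrow1$ with $|x_k|<r_n$ for $k\le n$.

*Step 2: Finite blocks.* The map $\ell=\tanh(u_0/4):M\to\mathbb D$ has a holomorphic right inverse $\sigma$, and each $\ell^{-1}(x_k)$ is a leaf.

Fix $n$, and work in a finite-dimensional subspace of $E$ that contains the ranges of $\phi_1,\dots,\phi_n$. For $j\le n$, label the leaves $\ell^{-1}(x_k)$, $k\le n$, by $\phi_j(x_k)$. This family is admissible, since $\phi_j\circ\ell$ extends it. By Lemma 3.2, the images of these $n$ families under suitable automorphisms $\gamma_{n}^{1},\dots,\gamma_n^n$ have an admissible union.

Apply Theorem 4.1 to this union and the points $\gamma_n^j\sigma(x_k)$, with $m=n$ and $\varepsilon=1/n$. We get a finite set $\Gamma_n$ and a holomorphic map $H_n:M\to X$ with relatively compact range, such that
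$$H_n\big(\gamma\gamma_n^j\sigma(x_k)\big)=\phi_j(x_k)\qquad(\gamma\in\Gamma_n,\ j,k\le n). \tag{5.1}$$
Let $P_n$ be the finite set of points of $M$ appearing in (5.1).

Choose a domain $O_n\Subset M$ that contains $o$ and all the sets $\gamma\gamma_n^j\sigma(r_n\overline{\mathbb D})$. If $O_n$ is large enough, part 2 of Theorem 4.1 holds for maps $g$ defined only on $O_n$. Otherwise Montel's theorem would produce a map on $M$ that violates it.

*Step 3: The map $F$.* Choose $\varepsilon_n<1/2$, decreasing to $0$, so that the closed $3\varepsilon_n$-neighborhood of $[0,1]\cdot H_n(M)$ lies in $X$. We shall take $\alpha_n,\beta_n$ from (A1) for the domain $O_n$, and put
$$c_n=\operatorname{Re}v(\beta_n(o)),\qquad\psi_n=\exp\big(-\delta_n(v-c_n)^2\big).$$
By the Schwarz–Pick lemma for the strip, $|v\circ\beta_n-c_n|$ has a bound on $P_n$ that does not depend on $\beta_n$. So we can fix $\delta_n>0$ in advance so that $\psi_n$ has defect less than $\varepsilon_n$, and $|\psi_n-1|<\varepsilon_n$ on $\beta_n(P_n)$.

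Let $b_0=0$. Once $\psi_1,\dots,\psi_{n-1}$ are chosen, take $b_n>b_{n-1}+1$ so large that
$$\sum_{k<n}|\psi_k|<\varepsilon_n\quad\text{where }\operatorname{Re}v\ge b_n .$$
Then take $\alpha_n,\beta_n$ with $c_n$ so large that
$$|\psi_n|<2^{-n}\varepsilon_n\quad\text{where }\operatorname{Re}v\le b_n .$$
Define
$$F=\sum_n\psi_n\cdot(H_n\circ\alpha_n).$$
The series converges locally uniformly on $\Omega$. Where $b_n\le\operatorname{Re}v\le b_{n+1}$, we have $\sum_{k\ne n}|\psi_k|<2\varepsilon_n$. The same holds with $n=1$ where $\operatorname{Re}v\le b_1$. Hence $F$ maps $\Omega$ into $X$.

On $\beta_n(P_n)$ we have $|\psi_n|>1/2$, so $b_n<\operatorname{Re}v<b_{n+1}$ there. Therefore
$$\|F\circ\beta_n-H_n\|\le3\varepsilon_n\quad\text{on }P_n. \tag{5.2}$$

*Step 4: The limit.* Let $I$ be the set of pairs $\nu=(n,\gamma)$ with $\gamma\in\Gamma_n$. For $j\le n$ put
$$\sigma_{\nu,j}=\beta_n\circ\gamma\circ\gamma_n^j\circ\sigma:\ r_n\mathbb D\to\Omega .$$
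For a finite set $\mathcal F\subset H^\infty(\Omega)$ and an integer $l\ge1$, let $I(\mathcal F,l)$ be the set of $\nu=(n,\gamma)$ such that $n\ge l$ and
$$|g(\sigma_{\nu,j}(x_k))-g(\sigma_{\nu,j'}(x_{k'}))|\le1/l$$
whenever $g\in\mathcal F$, the indices $j,k,j',k'$ are at most $l$, and $\phi_j(x_k)=\phi_{j'}(x_{k'})$.

This set is non-empty. To see this, take $n$ large and apply Step 2 to a fixed small multiple of the vector $(g\circ\beta_n)_{g\in\mathcal F}$. The sets $I(\mathcal F,l)$ decrease as $\mathcal F$ and $l$ increase, so some ultrafilter $\mathfrak U$ on $I$ contains them all.

For $g\in H^\infty(\Omega)$, let $g_j=\lim_{\mathfrak U}g\circ\sigma_{\nu,j}$. This is holomorphic on $\mathbb D$ and bounded by $\|g\|$. By the choice of $\mathfrak U$, the formula
$$u_g(\phi_j(x_k))=g_j(x_k)$$
defines a function $u_g$ on $X\cap E_{\mathbb Q}$. The map $g\mapsto u_g$ is a unital homomorphism. By (5.1) and (5.2),
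$$u_{h\circ F}=h|_{X\cap E_{\mathbb Q}}\qquad\text{for }h\in H^\infty(X). \tag{5.3}$$

*Step 5: The limit is holomorphic.* Apply the Schwarz lemma to the disks $w+\zeta(w'-w)/x_k$, with $w,w'\in X\cap E_{\mathbb Q}$ and $x_k\neq0$. It shows that $u_g$ is Lipschitz near each point of $X\cap E_{\mathbb R}$, so it extends continuously to that set. Every real disk $\phi$ in $X$ is a uniform limit of disks $\phi_j$. By Montel's theorem, $u_g\circ\phi$ has a holomorphic extension to $\mathbb D$ bounded by $\|g\|$.

By Lemma 2.2, $u_g$ extends holomorphically, with the same bound, to $X\cap E'$ for every finite-dimensional conjugation-invariant subspace $E'$. These extensions agree, because they are determined by their values at real points. Every finite subset of $E$ lies in such a subspace. So together they define a function $Rg\in H^\infty(X)$ with $\|Rg\|\le\|g\|$.

An element of $H^\infty(X)$ is determined by its values on $X\cap E_{\mathbb Q}$. Hence $R$ is a unital homomorphism, and (5.3) gives $R(h\circ F)=h$. $\square$

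## 6. $H^\infty(\Omega)$ as a Banach space

*Proof of Theorem 1.6.* Let $Y$ be separable, and apply Theorem 1.5 to its open unit ball. Define
$$J:Y^*\to H^\infty(\Omega),\quad Jy^*=y^*\circ F,\qquad\qquad Q:H^\infty(\Omega)\to Y^*,\quad Qg=d(Rg)(0).$$
Both are contractions, the second by Cauchy's estimate, and $QJ=\mathrm{id}$. This proves the first assertion. In particular $C_\infty$, being the dual of the $\ell^1$-sum of the spaces $G_n^*$, is complemented in $H^\infty(\Omega)$.

Conversely, the dual of any separable $Y$ is isomorphic to a complemented subspace of $C_\infty$ [Jo]. We recall the argument. Let $Y_1\subset Y_2\subset\cdots$ be finite-dimensional subspaces with dense union. Restriction embeds $Y^*$ in the $\ell^\infty$-sum of the $Y_n^*$, and a pointwise limit along a free ultrafilter is a left inverse. That sum is isomorphic to a subsum of $C_\infty$. This applies to $H^\infty(\Omega)$, which is weak-* closed in $L^\infty(\Omega)$ and so has a separable predual.

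We finish with Pełczyński's decomposition method. Write $H=H^\infty(\Omega)$ and $C_\infty\cong H\oplus Z$. Since $C_\infty\cong\ell^\infty(C_\infty)$,
$$C_\infty\cong\ell^\infty(H)\oplus\ell^\infty(Z)\cong H\oplus C_\infty .$$
Also $H\cong C_\infty\oplus Z'$ for some $Z'$, and $C_\infty\cong C_\infty\oplus C_\infty$. So $H\cong C_\infty\oplus H$, and hence $H\cong C_\infty$. $\square$

**Proposition 6.1.** *Let $\Omega$ be $\mathbb D^d$ or $\mathbb B^d$, with $d\ge2$. For every finite-dimensional normed space $G$ and every $\varepsilon>0$, the identity of $G$ factors through $A(\Omega)$ by two operators whose norms have product less than $1+\varepsilon$.*

*Proof.* Take $J$ and $Q$ as above, with $Y^*=G$. By the principle of local reflexivity, applied to $Q^*$, there is a weak-* continuous $Q':H^\infty(\Omega)\to G$ with $\|Q'\|<1+\varepsilon/2$ and $Q'J=\mathrm{id}$.

For $r<1$ define a contraction $J_r:G\to A(\Omega)$ by $(J_rx)(z)=(Jx)(rz)$. As $r\to1$ we have $J_rx\to Jx$ weak-*, so $Q'J_r\to\mathrm{id}$. For $r$ near $1$, use $J_r$ and $(Q'J_r)^{-1}Q'$. $\square$

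*Proof of Corollary 1.7.* The three properties in parts 1 and 2 pass to complemented subspaces. By Theorem 1.6, $H^\infty(\Omega)$ contains complemented copies of the following spaces:

- Enflo's separable reflexive space without the approximation property [En];
- $\ell^2$, which fails the Dunford–Pettis property;
- $\ell^1=c_0^*$, which is not a Grothendieck space.

By Proposition 6.1, $A(\Omega)^*$ contains the spaces $\ell^\infty_n$ uniformly, so it has no finite cotype.

Finally, let $q$ be $1$ or $2$, and suppose every operator from $A(\Omega)$ to $\ell^q$ is $p$-summing. By the closed graph theorem and Proposition 6.1, the identities of the spaces $\ell^q_n$ have uniformly bounded $p$-summing norms. Then the identity of $\ell^q$ is $p$-summing, contrary to the Dvoretzky–Rogers theorem. $\square$

**Remark 6.2.** Let $X$ be the open unit ball of $c_0$ or of $\ell^2$. Then $H^\infty(X)$ is complemented in $H^\infty(\mathbb D^2)$ by Theorem 1.5, and $X$ retracts onto $\mathbb D^2$ or $\mathbb B^2$. The decomposition argument shows that $H^\infty(X)\cong C_\infty$ too. So the only ball or polydisk with a different space is the disk, where the Dunford–Pettis property holds.

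## 7. Further properties and spectral theory

Since $R$ is multiplicative, it transfers algebraic obstructions as well. S. Treil [Tr] proved that $H^\infty(\mathbb D)$ has Bass stable rank one.

**Corollary 7.1.** *For $\Omega$ as in Theorem 1.5, the Bass stable rank of $H^\infty(\Omega)$ is infinite.*

*Proof.* Take $X=\mathbb D^{2n}$, with coordinates $(z,w)$, and let $b=1-4\sum z_jw_j$. The functions $z_1\circ F,\dots,z_n\circ F,b\circ F$ generate the unit ideal.

Suppose the stable rank is at most $n$. Then, for some $g_1,\dots,g_n$, the functions $z_j\circ F+g_j\cdot(b\circ F)$ generate it as well. Applying $R$, we see that the map $(z_j+b\,Rg_j)_{j\le n}$ has no zero on $X$. Restricted to $\{(z,\bar z):|z|\le1/2\}$, it is a zero-free map from a closed ball to $\mathbb C^n$ that is the identity on the boundary. This contradicts Brouwer's theorem. $\square$

By Andô's theorem, every contractive unital representation of $A(\mathbb D^2)$ is completely contractive. This does not persist for bounded functions.

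**Corollary 7.2.** *There is a contractive unital representation of $H^\infty(\mathbb D^2)$ on $\mathbb C^4$ that is not completely contractive.*

*Proof.* S. Parrott's commuting nilpotent $4\times4$ matrices [Pa] give such a representation $\pi$ of $H^\infty(\mathbb D^3)$. Take $X=\mathbb D^3$ in Theorem 1.5. Then $\pi\circ R$ is contractive. Its composition with the complete contraction $h\mapsto h\circ F$ is $\pi$, so it is not completely contractive. $\square$

Our method needs leaves, and so says nothing about the approximation property for $H^\infty(\mathbb D)$. It also does not preserve continuity at the boundary, and we do not know the answer to the following.

**Question 7.3.** Are the ball algebras $A(\mathbb B^2)$ and $A(\mathbb B^3)$ isomorphic as Banach spaces?

## References

[AM] J. Agler and J. E. McCarthy, Norm preserving extensions of holomorphic functions from subvarieties of the bidisk, *Ann. of Math.* 157 (2003), 289–312.

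[B1] J. Bourgain, $H^\infty$ is a Grothendieck space, *Studia Math.* 75 (1983), 193–216.

[B2] J. Bourgain, New Banach space properties of the disc algebra and $H^\infty$, *Acta Math.* 152 (1984), 1–48.

[B3] J. Bourgain, The dimension conjecture for polydisc algebras, *Israel J. Math.* 48 (1984), 289–304.

[B4] J. Bourgain, The Dunford–Pettis property for the ball-algebras, the polydisc-algebras and the Sobolev spaces, *Studia Math.* 77 (1984), 245–253.

[BSZ] L. Brown, A. Shields and K. Zeller, On absolutely convergent exponential sums, *Trans. Amer. Math. Soc.* 96 (1960), 162–183.

[En] P. Enflo, A counterexample to the approximation problem in Banach spaces, *Acta Math.* 130 (1973), 309–317.

[Ga] T. W. Gamelin, *Uniform Algebras and Jensen Measures*, Cambridge University Press, 1978.

[GK] T. W. Gamelin and S. V. Kislyakov, Uniform algebras as Banach spaces, in *Handbook of the Geometry of Banach Spaces*, Vol. 1, North-Holland, 2001, 671–706.

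[Go] W. M. Goldman, *Complex Hyperbolic Geometry*, Oxford University Press, 1999.

[HS] L. F. Heath and T. J. Suffridge, Holomorphic retracts in complex $n$-space, *Illinois J. Math.* 25 (1981), 125–135.

[He] G. M. Henkin, The Banach spaces of analytic functions in a ball and in a bicylinder are nonisomorphic, *Funct. Anal. Appl.* 2 (1968), 334–341.

[Ho] K. Hoffman, Bounded analytic functions and Gleason parts, *Ann. of Math.* 86 (1967), 74–111.

[Jo] W. B. Johnson, A complementary universal conjugate Banach space and its relation to the approximation problem, *Israel J. Math.* 13 (1972), 301–310.

[KZ] K.-T. Kim and L. Zhang, On the uniform squeezing property of bounded convex domains in $\mathbb C^n$, *Pacific J. Math.* 282 (2016), 341–358. Theorem numbering follows arXiv:1306.2390.

[KM1] Ł. Kosiński and J. E. McCarthy, Extensions of bounded holomorphic functions on the tridisk, *Rev. Mat. Iberoam.* 36 (2020), 791–816.

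[KM2] Ł. Kosiński and J. E. McCarthy, Totally geodesic sets and Carathéodory geometry in the polydisk, arXiv:2611.28931.

[Pa] S. Parrott, Unitary dilations for commuting contractions, *Pacific J. Math.* 34 (1970), 481–490.

[Pe] A. Pełczyński, *Banach Spaces of Analytic Functions and Absolutely Summing Operators*, CBMS Regional Conference Series 30, Amer. Math. Soc., 1977.

[Tr] S. Treil, The stable rank of the algebra $H^\infty$ equals 1, *J. Funct. Anal.* 109 (1992), 130–154.
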